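\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\ep}{\epsilon}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{propo}{Proposition}[section]

\begin{document}
\title{Optimal convergence rates of sum-of-squares hierarchies through confining wells and degree cutoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the worst-case rate of convergence of the moment--sum-of-squares hierarchy for the minimum of a polynomial on a compact semialgebraic set. For every Archimedean system of constraints, however singular, the error of Lasserre's hierarchy at level $\Lambda$ is $O(\Lambda^{-2}\log^4\Lambda)$. If products of the constraints are allowed, as in Schm\"udgen's theorem, it is $O(\Lambda^{-2}\log^2\Lambda)$. A single example in three variables attains both bounds, logarithms included. If the active constraints have independent gradients at the minimizers, both errors are $O(\Lambda^{-4})$. This is optimal too, in particular on spheres, balls, simplices and cubes of dimension at least four. The proofs resemble the mechanism by which Fiore and Pisacane obtain fuzzy spheres: a harmonic well, tuned together with a cutoff, freezes the radial degrees of freedom.
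\end{abstract}

\section{Introduction}

In 1888 Hilbert showed that a nonnegative real polynomial need not be a sum of squares of polynomials. Artin restored the equivalence by allowing denominators, and Krivine and Stengle \cite{Kri,Ste74} extended his result to polynomials $f$ that are nonnegative on a set $S\subset\RR^D$ defined by polynomial constraints $g_i\ge0$, $h_j=0$. Much later it was found that on a compact $S$ the denominators can be traded for strict positivity. By Schm\"udgen's theorem \cite{Schm} a positive $f$ is, modulo the $h_j$, a combination of products of the $g_i$ with sums of squares as coefficients. By Putinar's \cite{Put} the products are not needed under a mild condition, called Archimedean. If the degree of all terms is cut off at $2\Lambda$, finding such a certificate is a semidefinite program. This gives the hierarchy of lower bounds for $f_{\min}:=\min_Sf$ introduced by Lasserre and Parrilo \cite{Las,Par}, now a standard tool of global optimization. We denote its error at level $\Lambda$ by $E^\Q_\Lambda$ for Putinar's certificates (Lasserre's hierarchy proper), and by $E^\T_\Lambda\le E^\Q_\Lambda$ for Schm\"udgen's.

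How fast these errors go to zero is a basic open problem of the subject; see the survey \cite{LauSloS}. For general $S$, Schweighofer \cite{Schw} proved $E^\T_\Lambda=O(\Lambda^{-c})$, and Nie and Schweighofer \cite{NieSch} proved $E^\Q_\Lambda=O(\log^{-c}\Lambda)$, with some $c>0$ depending on the constraints. Baldi and Mourrain \cite{BalMou} obtained a power law also for $E^\Q_\Lambda$. In their result and in its refinements \cite{BMP,TraToh,HVZ} the power is governed by a \L ojasiewicz exponent, and tends to zero as the constraints become more singular. On special sets polynomial kernels give more. Fang and Fawzi \cite{FanFaw} proved the rate $\Lambda^{-2}$ on spheres, and the same rate holds for $E^\T_\Lambda$ on balls, simplices \cite{Slo} and cubes \cite{LauSlo}. For $E^\Q_\Lambda$ on cubes Baldi and Slot \cite{BalSlo} obtained $\Lambda^{-1}$, which Gribling, de Klerk and Vera \cite{GKV} improved to $\Lambda^{-2}\log^3\Lambda$. Lower bounds are scarce. Stengle \cite{Ste96} treated a degenerate description of an interval, with error between $\Lambda^{-2}$ and $\Lambda^{-2}\log^2\Lambda$, and \cite{BalSlo} gives an example on the square with $E^\Q_\Lambda\ge c\Lambda^{-8}$.\footnote{This account, and our claims of novelty, refer to the literature known to us, which covers the preprints of 2026 only in part.}

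Our approach resembles a construction made for a different purpose. Fiore and Pisacane \cite{FioPis} place a quantum particle in a harmonic well around the unit sphere and project the theory below an energy cutoff. When the well and the cutoff are tuned together the radius is frozen, and what survives is a finite-dimensional (fuzzy) theory of the remaining variables. The feasible points of the dual semidefinite program at level $\Lambda$ are fuzzy versions of $S$ of the same kind (section \ref{genset}), and the freezing mechanism has two analogues in our proofs.

For arbitrary constraints the obstacle is that on a fuzzy $S$ a product of positive quantities need not be positive. We reweight the state by monomials whose exponents are confined by a harmonic well. This freezes the moduli of any given finite family of polynomials, after which signs multiply in the ordinary way. For regular constraints $f$ itself is the confining potential. Its stiff directions are frozen one at a time, each being split off as an exact square, and the cutoff is imposed only at the end. The splitting is that of Fefferman and Phong \cite{FefPho}.

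We find that for {\it every} $f$ and {\it every} system of constraints to which the theorems of Putinar and Schm\"udgen respectively apply
$$
E^\Q_\Lambda=O\!\left(\frac{\log^4\Lambda}{\Lambda^2}\right),\qquad\qquad
E^\T_\Lambda=O\!\left(\frac{\log^2\Lambda}{\Lambda^2}\right)
$$
(proposition \ref{general}). Thus no \L ojasiewicz exponent enters the rate. Neither bound can be improved (proposition \ref{generallow}). If the constraints are regular at the minimizers, then
$$
E^\T_\Lambda\le E^\Q_\Lambda=O(\Lambda^{-4})
$$
with no assumption on $f$ (proposition \ref{regular}), and again this is optimal (proposition \ref{regularlow}). In particular the true worst-case rate on spheres, balls, simplices and cubes of dimension at least four is $\Lambda^{-4}$, the square of the rate given by the kernel method.

Section \ref{genset} fixes the notation and the elementary rules of the calculus. Sections \ref{arbitrary} and \ref{reg} deal with arbitrary and with regular constraints. Section \ref{Conclu} compares the method with earlier ones and lists what remains open. The longer proofs are collected in the Appendix (section \ref{Appendix}).

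\section{General setting}
\label{genset}

Let $g_1,\dots,g_k,h_1,\dots,h_{k'}$ be real polynomials in $x=(x_1,\dots,x_D)$ such that
$$
S:=\{x\in\RR^D\,:\,g_i(x)\ge0,\ h_j(x)=0\ \mbox{ for all }i,j\}
$$
is nonempty and compact. We abbreviate $g_I:=\prod_{i\in I}g_i$, with $g_\emptyset=1$. Let $\T_\Lambda$ be the cone of finite sums of terms $g_Ip^2$ and $h_jp$, where $p\in\RR[x]$ and each term has degree at most $2\Lambda$. Let $\Q_\Lambda$ be the subcone where only $|I|\le1$ is allowed, and $\T,\Q$ the unions over $\Lambda$. The errors are
$$
E^\Q_\Lambda(f):=\inf\{\ep: f-f_{\min}+\ep\in\Q_\Lambda\},\qquad
E^\T_\Lambda(f):=\inf\{\ep: f-f_{\min}+\ep\in\T_\Lambda\}.
$$
Clearly $p^2\Q_\Lambda\subset\Q_{\Lambda+\deg p}$ and $\T_\Lambda\T_{\Lambda'}\subset\T_{\Lambda+\Lambda'}$.

Whenever we deal with $E^\Q_\Lambda$ we assume the Archimedean condition: $R^2-|x|^2\in\Q$ for some $R$. With $\T$ in place of $\Q$ this holds automatically, because every polynomial that is positive on the compact set $S$ belongs to $\T$ \cite{Schm}. In either case, adding $R^2-|x|^2$ to the $g_i$ shifts the level by at most a constant, and we may take $R$ so large that the new constraint is nowhere active on $S$. After rescaling $x$ and the $g_i$ we can therefore assume, when proving upper bounds, that
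$$
g_1\mbox{ is a positive multiple of }1-|x|^2,\qquad\quad \|g_i\|_1\le1\quad\mbox{for all }i .
$$
Here $\|u\|_1$ is the sum of the absolute values of the coefficients of $u$; it is a submultiplicative norm. Then $1-x_i^2\in\Q_1$. For monomials $\mu,\nu$ the identities
$$
1-x_i^2\mu^2=(1-\mu^2)+\mu^2(1-x_i^2),\qquad 2(1\pm\mu\nu)=(\mu\pm\nu)^2+(1-\mu^2)+(1-\nu^2)
$$
give our first rule,
\be
\|u\|_1\pm u\in\Q_\Lambda\qquad\mbox{if }\deg u\le2\Lambda. \label{R1}
\ee
By the Markov--Luk\'acs theorem, a polynomial $q(t)$ of degree at most $2j$ that is nonnegative on $[-1,1]$ equals $a(t)^2+(1-t^2)b(t)^2$ with $\deg a\le j$, $\deg b\le j-1$. Applying (\ref{R1}) to $u^2$ we get the second rule: for such $q$,
\be
q(u)\in\Q_{j\deg u}\qquad\mbox{if }\|u\|_1\le1. \label{R2}
\ee

A {\it state} of level $\Lambda$ is a linear functional $L$ on the polynomials of degree at most $2\Lambda$, nonnegative on $\Q_\Lambda$ and with $L(1)=1$. It satisfies the Cauchy--Schwarz inequality $L(pq)^2\le L(p^2)L(q^2)$ for $p,q$ of degree at most $\Lambda$. By (\ref{R1}), $1$ is an interior point of $\Q_\Lambda$. Hence, by the separation theorem, for every $u\notin\Q_\Lambda$ of degree at most $2\Lambda$ there is a state with $L(u)\le0$.

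The scalar product $L(pq)$ turns the polynomials of degree at most $j\le\Lambda$, modulo null vectors, into a Hilbert space $\Hi_j$. The coordinates projected on $\Hi_{\Lambda-1}$ are symmetric operators whose commutators vanish on $\Hi_{\Lambda-2}$, but in general not on the top level. If $L$ is the average over the unit circle or sphere, these are the fuzzy coordinates of \cite{FioPis} in the limit of an infinitely sharp well. So $E_\Lambda^\Q(f)$ measures how far below $f_{\min}$ the mean of $f$ can go on a fuzzy version of $S$.

Below, $C,c$ denote positive constants that may change from line to line and never depend on the cutoff. We use an auxiliary integer cutoff $\lambda$ and produce certificates of level $C\lambda$. The statements in terms of $\Lambda$ follow by taking $\lambda=\lfloor\Lambda/C\rfloor$.

\section{Arbitrary constraints: the rates $\Lambda^{-2}\log^2\Lambda$ and $\Lambda^{-2}\log^4\Lambda$}
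\label{arbitrary}

\begin{propo}\label{general}
There are $C,\Lambda_0$, depending only on the constraints and on $\deg f$, such that for all $\Lambda\ge\Lambda_0$
\be
E^\T_\Lambda(f)\le C\|f\|_1\frac{\log^2\Lambda}{\Lambda^2},\qquad\qquad
E^\Q_\Lambda(f)\le C\|f\|_1\frac{\log^4\Lambda}{\Lambda^2}. \label{rates}
\ee
The first bound requires only that $S$ be compact, the second the Archimedean condition.
\end{propo}

Subtracting $f_{\min}$ and rescaling, we may assume $f\ge0$ on $S$ and $\|f\|_1\le1$. The Krivine--Stengle theorem \cite[Cor.~4.4.3]{BCR} states that if $f\ge0$ on $S$ then
\be
fP=f^{2m}+P'\qquad\mbox{for some }P,P'\in\T\mbox{ and some integer }m\ge1. \label{KS}
\ee
In appendix \ref{uniform} we check that $m$, as well as the number, degrees and coefficients of the terms in $P,P'$, can be bounded in terms of the constraints and of $\deg f$.

To single out the region where $f$ is negative we use a Chebyshev polynomial $T_\lambda$, as Stengle did in his example \cite{Ste96}. For $0<\ep\le1$ let
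$$
\phi(t):=T_\lambda(1-t-\ep),\qquad\qquad\gamma:=4e^{-2\lambda\sqrt\ep}.
$$
Then $|\phi|\le1$ on $[-\ep,1]$. For $t\le-2\ep$ we have $\phi(t)\ge\frac12(1+\ep+\sqrt{2\ep})^\lambda\ge\frac12e^{\lambda\sqrt\ep}$, that is $\gamma\phi(t)^2\ge1$. From now on $\phi$ stands for $\phi(f)$. By (\ref{R2}),
\be
2-(f+\ep)\phi^2,\qquad f+2\ep+\gamma\phi^2,\qquad f+2\ep+\gamma\,(f/\ep)^{2m}\phi^2\qquad\in\ \Q_{C\lambda}. \label{filter}
\ee
This already settles the case of $\T$. By (\ref{KS}) and (\ref{filter})$_1$,
\be
2P-f^{2m}\phi^2=\left[2-(f+\ep)\phi^2\right]P+\phi^2(\ep P+P')\ \in\ \T_{C\lambda}. \label{product}
\ee
Hence $2\|P\|_1-f^{2m}\phi^2\in\T_{C\lambda}$ by (\ref{R1}), and (\ref{filter})$_3$ gives
$$
f+2\ep+2\gamma\ep^{-2m}\|P\|_1\in\T_{C\lambda}.
$$
For $\sqrt\ep=(2m+1)\lambda^{-1}\log\lambda$ and large $\lambda$ we have $\gamma\ep^{-2m}\le4\lambda^{-2}$. This proves (\ref{rates})$_1$.

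\subsection{Freezing the moduli by a harmonic well}

Step (\ref{product}) is not available for $\Q$, which is not closed under products. We replace it by the following statement. For a family $u_0,\dots,u_N$ we write $u^\alpha:=\prod_iu_i^{\alpha_i}$, and in this section $|\beta|^2:=\sum_i\beta_i^2$.

\begin{propo}\label{freeze}
Let $u_0,\dots,u_N$ be polynomials with $\|u_i\|_1\le1$. Let $0<\kappa\le\frac1{10}$, $0<\eta<1$, and
$$
b:=\kappa^{-1}\log(1/\eta),\qquad\qquad B:=\lceil(N+2)b\rceil+2.
$$
Let $\phi$ be a polynomial and $L$ a state of level at least $\deg\phi+B\sum_i\deg u_i$, with $L(\phi^2)>0$. Then there is $\alpha\in\{0,\dots,B-2\}^{N+1}$ such that
\be
Z:=L(\phi^2u^{2\alpha})\ \ge\ L(\phi^2)\,e^{-(N+1)\kappa b^2}, \label{cost}
\ee
and such that $\omega(p):=L(\phi^2u^{2\alpha}p)/Z$ and $s_i:=\eta e^{\kappa\alpha_i}$ fulfill
\begin{align}
&\omega(u^{2\beta})\le\min\left\{1,\ s^{2\beta}e^{\kappa|\beta|^2}\right\} &&\mbox{for all }\beta\in\{0,1,2\}^{N+1}, \label{moments}\\[4pt]
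&s_i\le2,\qquad\omega\!\left((u_i^2-s_i^2)^2\right)\le8\kappa s_i^4 &&\mbox{if }\alpha_i\ge1. \label{frozen}
\end{align}
\end{propo}

In other words, in the state $\omega$ each $u_i$ either has size at most about $\eta$ (if $\alpha_i=0$), or has its modulus frozen at the value $s_i$ with a small {\it relative} error. The level required is only logarithmic in $1/\eta$.

\begin{proof}
Let $M(\alpha):=L(\phi^2u^{2\alpha})$ for $\alpha\in\{0,\dots,B\}^{N+1}$. It is nonnegative, and nonincreasing in each $\alpha_i$ because $1-u_i^2\in\Q_{\deg u_i}$. We introduce the well $V(\alpha):=\kappa\sum_i(\alpha_i-b)^2$ and choose $\alpha$ maximizing $Me^{-V}$. Comparison with $\alpha=0$ gives (\ref{cost}). It also gives $V(\alpha)\le V(0)$, whence $\alpha_i\le(N+2)b\le B-2$. So whenever $-\alpha_i\le\beta_i\le2$ for all $i$ we may compare with $\alpha+\beta$, and find
\be
M(\alpha+\beta)/M(\alpha)\le e^{V(\alpha+\beta)-V(\alpha)}=s^{2\beta}e^{\kappa|\beta|^2}. \label{compare}
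\ee
Together with the monotonicity of $M$ this is (\ref{moments}).

Let $\alpha_i\ge1$, and let $e_i$ be the $i$-th unit vector. By the Cauchy--Schwarz inequality $M(\alpha)^2\le M(\alpha-e_i)M(\alpha+e_i)$. Hence (\ref{compare}) with $\beta=-e_i$ yields $1\ge\omega(u_i^2)\ge s_i^2e^{-\kappa}$. Therefore $s_i\le2$, and
$$
\omega\!\left((u_i^2-s_i^2)^2\right)\le s_i^4\left(e^{4\kappa}-2e^{-\kappa}+1\right)\le8\kappa s_i^4 .
$$
\end{proof}

\subsection{Convergence of Lasserre's hierarchy}

We now prove (\ref{rates})$_2$. Write (\ref{KS}) as $f^{2m}+P'+(-f)P=0$. Let $u_0:=-f$ and $u_i:=g_i$ for $1\le i\le k$. Let $u_{k+1},\dots,u_N$ be the squares occurring in the terms $g_Ip^2$ of $P,P'$, one for each term, divided by a constant $A\ge1$ so that $\|u_i\|_1\le1$. With $u_J:=\prod_{i\in J}u_i$ the identity becomes
\be
u_0^{2m}+A\sum_{\nu}u_{J_\nu}+\sum_jh_jp_j=0, \label{KS'}
\ee
with at most $N$ sets $J_\nu\subset\{0,\dots,N\}$. Note that $u_i\in\Q$ for $i\ge1$. We tune the parameters as follows:
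$$
\sqrt\ep:=K\,\frac{\log^2\lambda}\lambda,\qquad\quad\kappa:=\frac1{36(N+1)^2},\qquad\quad\eta:=\frac{(\ep/2)^{2m}}{4AN}.
$$
The constant $K\ge1$ will be fixed shortly, and $\lambda$ is so large that $\lambda^{-2}\le\ep\le1$. Then $b\le C\log\lambda$, with $C$ independent of $K$. Hence there is a constant $C_0$ such that, with $\Lambda:=C_0\lambda$, proposition \ref{freeze} applies to states of level $\Lambda$, and all the elements of $\Q$ to which we apply $L$ below lie in $\Q_\Lambda$.

We claim that $f+3\ep\in\Q_\Lambda$. If not, there is a state with $L(f)\le-3\ep$, and (\ref{filter})$_2$ gives $L(\phi^2)\ge\ep/\gamma$. Take $\alpha,Z,\omega,s_i$ from proposition \ref{freeze}. By (\ref{cost}),
$$
\tau:=\frac2Z\le\frac8\ep\exp\left[-2K\log^2\lambda+C\log^2\lambda\right].
$$
We fix $K$ so large that, for all large $\lambda$,
\be
18\,\tau\le\kappa\,(\ep/4)^3. \label{tau}
\ee

First we show that $u_0$ is almost positive in the state $\omega$. Multiply (\ref{filter})$_1$ by $u^{2\alpha}p^2$, where $\deg p\le\deg f$, and apply $L$. Since $L(u^{2\alpha}p^2)\le\|p\|_1^2$ by (\ref{R1}), we obtain
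\be
\omega(u_0p^2)\ge\ep\,\omega(p^2)-\tau\|p\|_1^2. \label{almost}
\ee
For $p=1$ this gives $\omega(u_0)\ge\ep/2$. The difference between $t^{2m}$ and any of its tangent lines is a nonnegative polynomial in one variable, hence a sum of squares. Therefore
\be
\omega(u_0^{2m})\ge\omega(u_0)^{2m}\ge(\ep/2)^{2m}. \label{main}
\ee
Moreover $s_0^2e^\kappa\ge\omega(u_0^2)\ge\ep^2/4$ by (\ref{moments}). So $s_0\ge\ep/4>\eta$, and consequently $\alpha_0\ge1$.

Next we show that the signs are frozen together with the moduli:
\be
\omega\!\left((u_i-s_i)^2\right)\le9\kappa s_i^2\qquad\mbox{if }\alpha_i\ge1. \label{signs}
\ee
We apply $\omega$ to the identity
$$
(u_i^2-s_i^2)^2=s_i^2(u_i-s_i)^2+u_i^2(u_i-s_i)^2+2s_i\,u_i(u_i-s_i)^2 .
$$
For $i\ge1$ the last two terms have nonnegative mean, and (\ref{signs}) follows from (\ref{frozen}). For $i=0$ we use (\ref{almost}) with $p=u_0-s_0$, which has $\|p\|_1\le3$. The last term then has mean at least $-18s_0\tau$, which is at least $-\kappa s_0^4$ by (\ref{tau}). So (\ref{signs}) holds again.

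Finally we evaluate the products in (\ref{KS'}). If $\alpha_i\ge1$ for all $i\in J$, we write
$$
\prod_{i\in J}\frac{u_i}{s_i}-1=\sum_{i\in J}\left(\frac{u_i}{s_i}-1\right)\prod_{j\in J,\,j<i}\frac{u_j}{s_j}.
$$
By the Cauchy--Schwarz inequality, (\ref{signs}) and (\ref{moments}), the mean of the right-hand side has modulus at most $3(N+1)\sqrt\kappa\,e^{\kappa(N+1)/2}<1$. Hence $\omega(u_J)\ge0$. If instead $\alpha_i=0$ for some $i\in J$, then (\ref{moments}) gives
$$
|\omega(u_J)|\le\omega(u_i^2)^{1/2}\,\omega\big(u_{J\setminus\{i\}}^2\big)^{1/2}\le2\eta.
$$
Also $\omega(h_jp_j)=0$. Applying $\omega$ to (\ref{KS'}) and using (\ref{main}) we find
$$
0\ge(\ep/2)^{2m}-2AN\eta=\tfrac12(\ep/2)^{2m},
$$
a contradiction. Thus $f+3\ep\in\Q_{C_0\lambda}$, and proposition \ref{general} is proved. \hfill$\square$

\subsection{Optimality of the logarithms}

The logarithms in (\ref{rates}) are really there. In appendix \ref{prooflow} we prove

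\begin{propo}\label{generallow}
In $\RR^3$ consider $f=z$ and the constraints
\be
g_1=1-x^2-y^2-z^2,\qquad g_2=x,\qquad g_3=y,\qquad g_4=z\,(xy+z^8). \label{example}
\ee
There is $c>0$ such that for all large $\Lambda$
$$
E^\T_\Lambda(f)\ge c\,\frac{\log^2\Lambda}{\Lambda^2},\qquad\qquad E^\Q_\Lambda(f)\ge c\,\frac{\log^4\Lambda}{\Lambda^2}.
$$
\end{propo}

Here $S$ is the positive octant of the unit ball, so $f_{\min}=0$. On the plane $z=-\ep$ the constraints demand $x,y\ge0$ and $xy\le-\ep^8$. The point $x=y=0$ violates them only by a power of $\ep$, and this produces the first bound. For the second we use a functional that satisfies them exactly up to a degree of order $\log(1/\ep)$. Its moments have the Gaussian growth met in (\ref{moments}).

\section{Regular constraints: the rate $\Lambda^{-4}$}
\label{reg}

We call the constraints {\it regular} at $x_0\in S$ if the gradients at $x_0$ of all the $h_j$ and of those $g_i$ that vanish at $x_0$ are linearly independent. This is the usual linear independence constraint qualification.

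\begin{propo}\label{regular}
Assume the Archimedean condition, and that the constraints are regular at every global minimizer of $f$ on $S$. Then $E^\Q_\Lambda(f)=O(\Lambda^{-4})$. If they are regular at every point of $S$, then $E^\Q_\Lambda(f)\le C\|f\|_1\Lambda^{-4}$ for $\Lambda\ge\Lambda_0$, with $C,\Lambda_0$ depending only on the constraints and on $\deg f$. The same holds for $E^\T_\Lambda$ without the Archimedean condition.
\end{propo}

The last sentence follows from the others by the normalization of section \ref{genset}. We first work on the cube $\square:=[-1,1]^n$. We denote its coordinates by $\xi_i$, and by $\Q^\square_\Lambda$ the cones $\Q_\Lambda$ of the constraints $1-\xi_i^2\ge0$. The substitution $\xi_i=\cos\theta_i$ turns a smooth function on $\square$ into a smooth function on the torus $\TT^n=(\RR/2\pi\ZZ)^n$ that is even in each variable.

\subsection{Freezing the stiff directions and imposing the cutoff}

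We call a countable family of smooth real functions $\psi_\nu$ on $\RR^n$ or $\TT^n$ {\it admissible}, with scales $\delta_\nu\in(0,1]$, if each point lies in at most $N_0$ of their supports and, for all multi-indices $\gamma$ of order $|\gamma|\ge0$,
\be
|\partial^\gamma\psi_\nu|\le C_\gamma\,\delta_\nu^{\,2-|\gamma|}. \label{adm}
\ee

\begin{propo}\label{decomp}
Let $F\ge0$ be smooth on $\TT^n$ and even in each variable. Then $F=\sum_\nu\psi_\nu^2$ for an admissible family in which each $\psi_\nu$ is odd in at most one variable and even in the others. The number $N_0$ depends only on $n$. Each $C_\gamma$ depends only on $n,\gamma$ and on bounds for $F$ and finitely many of its derivatives.
\end{propo}

The proof is in appendices \ref{proofFP} and \ref{parity}. Apart from the parity condition this is the Fefferman--Phong decomposition \cite{FefPho}, with the scale of each piece recorded. The parity condition is what will avoid products of constraints.

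As a cutoff we use the Fourier multiplier $\Pi:=\chi(-i\partial/\lambda)$. Here $\chi$ is real, smooth, even in each variable, supported in $[-1,1]^n$, and equal to $1$ near $0$. The operator $\Pi$ preserves parities, and its values are trigonometric polynomials of degree at most $\lambda$ in each variable. It is the convolution with $\lambda^n\check\chi(\lambda\theta)$, where the Schwartz function $\check\chi$ has integral $1$ and vanishing moments of positive order. Taylor's formula and Minkowski's inequality give, for scalar or $\ell^2$-valued $\Psi$,
\be
\sup|\Pi\Psi|\le C\sup|\Psi|,\qquad\quad\sup|\Pi\Psi-\Psi|\le C\lambda^{-5}\max_{|\gamma|=5}\sup|\partial^\gamma\Psi|. \label{jackson}
\ee

For $\delta=1,\frac12,\frac14,\dots$ let $\Psi_\delta$ be the vector of those $\psi_\nu$ with $\delta/2<\delta_\nu\le\delta$. Since the supports have bounded overlap, $|\partial^\gamma\Psi_\delta|\le C\delta^{2-|\gamma|}$ for $|\gamma|\le5$. By (\ref{jackson}), $|\Pi\Psi_\delta|^2$ differs from $|\Psi_\delta|^2$ by at most $C\delta^2\cdot\lambda^{-5}\delta^{-3}$. Discarding the scales below $1/\lambda$ we obtain
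\be
\Big|F-\sum_{\delta\ge1/\lambda}|\Pi\Psi_\delta|^2\Big|\ \le\ C\sum_{\delta\ge1/\lambda}\lambda^{-5}\delta^{-1}+C\sum_{\delta<1/\lambda}\delta^4\ \le\ C\lambda^{-4}. \label{four}
\ee
The series of the $(\Pi\psi_\nu)^2$ in (\ref{four}) converges pointwise within a finite-dimensional space of functions, hence uniformly. So we may keep only finitely many of its terms. By its parity, each $\Pi\psi_\nu$ equals $p(\xi)$ or $\sin\theta_i\,p(\xi)$ for a polynomial $p$ of degree at most $n\lambda$, and its square is $p^2$ or $(1-\xi_i^2)p^2$. We conclude that for every smooth $F\ge0$ on $\square$
\be
\mbox{there is }\ \sigma\in\Q^\square_{C\lambda}\ \mbox{ with }\ \sup_\square|F-\sigma|\le C\lambda^{-4}. \label{approx}
\ee

To make this an exact certificate we need to absorb a remainder whose degree is comparable with the cutoff. In appendix \ref{proofabs} we prove that this costs only a constant factor:

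\begin{propo}\label{absorb}
There is $C$, depending only on $n$, such that $C\pm u\in\Q^\square_{C\lambda}$ for every $\lambda\ge1$ and every polynomial $u$ of degree at most $\lambda$ with $|u|\le1$ on $\square$.
\end{propo}

\subsection{Realization of $S$ inside a cube}

We now prove proposition \ref{regular}, assuming $f_{\min}=0$. Let $n:=D+k$, write $\xi=(x,t)$, and set $w_i:=1+t_i-g_i(x)$. We claim that there are functions $a_i,b_j$, smooth near $\square$, such that
\be
F:=f+\sum_ia_iw_i+\sum_jb_jh_j\ \ge0\qquad\mbox{on }\square. \label{lift}
\ee
By a partition of unity it suffices to find them near each point $(x_0,t_0)\in\square$. If one of the $w_i,h_j$ does not vanish there, we divide $-f$ by it and achieve $F=0$. Otherwise $x_0\in S$. If $f(x_0)>0$ we take $F=f$.

In the remaining case the constraints are regular at $x_0$. Let $I:=\{i:g_i(x_0)=0\}$. Complete $(g_i)_{i\in I}$ and $h=(h_j)$ by functions $z$ to a system of local coordinates near $x_0$, with inverse map $X$. For $(x,t)\in\square$ near $(x_0,t_0)$ the point $X\big((1+t_i)_{i\in I},0,z(x)\big)$ lies in $S$, because $1+t_i\ge0$ and the inactive constraints stay positive. Let $F(x,t)$ be the value of $f$ at this point. Since $x=X\big((g_i(x))_{i\in I},h(x),z(x)\big)$, integrating the gradient of $f\circ X$ along the segment joining the two arguments shows that $F$ has the form (\ref{lift}). This proves the claim.

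Take $\sigma$ from (\ref{approx}). By (\ref{jackson}) the polynomial
$$
u:=f+\sum_i(\Pi a_i)\,w_i+\sum_j(\Pi b_j)\,h_j-\sigma
$$
fulfills $|u|\le C\lambda^{-4}$ on $\square$, and its degree is at most $C\lambda$. By proposition \ref{absorb}, $u+\sigma+C\lambda^{-4}\in\Q^\square_{C\lambda}$. We now substitute $t_i=g_i(x)-1$. The $w_i$ vanish, and degrees are multiplied at most by a constant. The constraints of the cube become $1-x_i^2\in\Q$ and
$$
1-t_i^2=g_i(2-g_i)=\tfrac12\left[g_i(2-g_i)^2+g_i^2(2-g_i)\right],
$$
which is in $\Q$ by (\ref{R1}). Hence $f+C\lambda^{-4}\in\Q_{C\lambda}$.

If the constraints are regular on all of $S$, we use the local coordinates at every $x_0\in S$, whatever the value of $f(x_0)$. Then $F,a_i,b_j$ depend linearly on $f$. So their derivatives, and with them all our constants, are bounded uniformly for $f$ of given degree with $\|f\|_1\le1$. \hfill$\square$

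\subsection{Optimality of the exponent}

The quartic form of Choi and Lam \cite{ChoLam},
$$
W:=x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2+x_4^4-4x_1x_2x_3x_4,
$$
is nonnegative and is not a sum of squares. Such forms are known to obstruct finite convergence \cite{Sche}. In appendix \ref{proofreglow} we make the obstruction quantitative:

\begin{propo}\label{regularlow}
Assume either that $D\ge4$, $k'=0$ and all $g_i(0)>0$, or that $S$ is the sphere $S^d$, $d\ge4$, described by $1-|x|^2=0$. Then there is $c>0$ such that $E^\Q_\Lambda(W)\ge E^\T_\Lambda(W)\ge c\,\Lambda^{-4}$ for all $\Lambda\ge2$.
\end{propo}

After a translation, the first case covers every strictly feasible system of inequalities in at least four variables.

\section{Final remarks and outlook}
\label{Conclu}

Our results can be read as degree bounds. Fix the constraints and $\deg f$, let $f>0$ on $S$, and set $\varkappa:=2+\|f\|_1/f_{\min}$. Then $f$ has a Putinar certificate of degree $O(\varkappa^{1/2}\log^2\varkappa)$ and a Schm\"udgen certificate of degree $O(\varkappa^{1/2}\log\varkappa)$. For everywhere regular constraints both degrees are $O(\varkappa^{1/4})$. The polynomials $z+\ep$ and $W+\ep$ show that none of the three orders can be lowered.

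It is instructive to see why the kernel method stops at $\Lambda^{-2}$ on the sphere. It also bounds the lowest eigenvalue of $f$ projected on the harmonics of degree at most $\Lambda$, that is on the fuzzy sphere. This eigenvalue exceeds $f_{\min}$ by an amount of order $\Lambda^{-2}$ already for linear $f$ \cite{dKL}, because a cut-off wave function cannot sit exactly at the bottom of a harmonic well. In (\ref{four}) the harmonic directions have been split off as exact squares, and only the quartic ones are paid for.

Several of our tools have precedents. Reweighting a state by a high power of a polynomial, so as to fix its value, was used by Barak, Kothari and Steurer \cite{BKS}. Proposition \ref{freeze} is a version for several polynomials at once with the cost (\ref{cost}) under control, and it plays the role that the multiplicativity of pure states has in the qualitative proof of Putinar's theorem in \cite{BSS}. The passage from (\ref{KS}) to a certificate without denominators goes back, without rates, to \cite{Schm,BerWor}. The signs in appendix \ref{prooflow} are those of the classical semiordering in which $x$, $y$ and $-xy$ are positive \cite{PreDel}, and extremal polynomial inequalities were used for lower bounds in \cite{Ste96,BalSlo}. Bach and Rudi \cite{BacRud} truncate a smooth sum-of-squares decomposition on the torus, assuming a nondegenerate minimum. Introducing the values of the $g_i$ as new variables is a device of \cite{Schw}, used also in \cite{TraToh,HVZ}.

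Some questions remain open. We determine the dependence on $\Lambda$ only. Our constants are not explicit, those of section \ref{arbitrary} inherit the size of the identity (\ref{KS}), and we do not improve on \cite{FanFaw} when the dimension grows with $\Lambda$. We have not determined the worst rate for a fixed $f$ on regular sets of dimension below four. Finally, the hierarchy is exact at a finite level if, besides regularity, strict complementarity and the second order sufficient condition hold at all minimizers \cite{Nie}. It would be interesting to know which rates occur between this case and the extreme ones found here.

\section{Appendix}
\label{Appendix}

We shall use twice the normalized Fej\'er kernel
\be
\Phi_\lambda(\theta):=\frac{\sin^2(\lambda\theta/2)}{\lambda^2\sin^2(\theta/2)}. \label{fejer}
\ee
It is an even trigonometric polynomial of degree $\lambda-1$ and mean $1/\lambda$. It fulfills $0\le\Phi_\lambda\le\Phi_\lambda(0)=1$, and $\Phi_\lambda\ge4/\pi^2$ for $|\theta|\le\pi/\lambda$. Its translates by $\theta_a:=2\pi a/\lambda$, $0\le a<\lambda$, add up to $1$.

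\subsection{Uniformity of the identity (\ref{KS})}
\label{uniform}

Fix a degree, and let $f_v$ be the polynomial with coefficient vector $v$. The set of $v$ such that $\|f_v\|_1\le1$ and $f_v\ge0$ on $S$ is compact, and semialgebraic by the Tarski--Seidenberg theorem. Every closed semialgebraic set is a finite union of sets $Y=\{v:q_1(v)\ge0,\dots,q_l(v)\ge0\}$ with polynomial $q_i$ \cite[Thm.~2.7.2]{BCR}. For each such $Y$ we apply the Krivine--Stengle theorem to $f_v(x)$, a polynomial in $(v,x)$ that is nonnegative on $Y\times S$. We then fix $v\in Y$. The $q_i(v)$ become bounded nonnegative numbers, whose square roots we absorb in the squares. This gives (\ref{KS}) with bounded exponent and with bounded number, degrees and coefficients of the terms.

\subsection{Proof of proposition \ref{generallow}}
\label{prooflow}

Let $0<\ep\le10^{-2}$ and $\Omega:=[\ep,\frac12]^3$. On $\Omega$ we have $g_1\ge\frac14$, $g_2,g_3\ge\ep$ and $g_4\ge\ep^3$. We recall two classical inequalities for a real polynomial $q$ of degree at most $\Lambda$ in one variable:
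$$
\sup_{[-1,1]}q^2\le\frac{(\Lambda+1)^2}2\int_{-1}^1q^2,\qquad\quad
|q(w)|\le\max_\pm\left|w\pm\sqrt{w^2-1}\right|^\Lambda\sup_{[-1,1]}|q|\quad(w\in\mathbb C).
$$
The first follows from the Legendre expansion, and the second is Bernstein's. Let $p(x,y,z)$ have degree at most $\Lambda$. We apply both inequalities in each variable, after mapping $[\ep,\frac12]$ onto $[-1,1]$; the complex disc of radius $\ep$ around $0$ goes to points $w=-1+O(\ep)$. It follows that on the polydisc $|x|,|y|,|z|\le\ep$
$$
|p|^2\le\Gamma\int_\Omega p^2,\qquad\qquad\Gamma:=C_1\Lambda^6e^{C_1\Lambda\sqrt\ep},
$$
with an absolute constant $C_1$. We write $\tilde u(x,y):=u(x,y,-\ep)$. By Cauchy's estimates the coefficients of $\tilde p=\sum p_{ab}x^ay^b$ fulfill
\be
p_{ab}^2\le\ep^{-2(a+b)}\,\Gamma\int_\Omega p^2. \label{coeff}
\ee
In both cases we use a functional of the form
$$
L(u):=L_0(\tilde u)+\ep\int_\Omega u,\qquad\qquad L_0(1)=1.
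$$
Then $1\le L(1)\le2$ and $L(z)\le-\ep/2$. So if $L$ is nonnegative on $\T_\Lambda$ or on $\Q_\Lambda$, the corresponding error is at least $\ep/4$.

\medskip\noindent{\it The cone $\T_\Lambda$.} Let $L_0$ be the evaluation at $x=y=0$. The only products $g_I$ that are negative at $(0,0,-\ep)$ are $g_4$ and $g_1g_4$. They are at least $-\ep^9$ there, and at least $\ep^3/4$ on $\Omega$. By (\ref{coeff}), $L\ge0$ on $\T_\Lambda$ provided $\ep^5\Gamma\le\frac14$. Choose $\sqrt\ep=(C_1\Lambda)^{-1}\log\Lambda$. Then $\ep^5\Gamma=O(\Lambda^{-3}\log^{10}\Lambda)$, and the first bound follows.

\medskip\noindent{\it The cone $\Q_\Lambda$.} Let $\ell\ge0$ be the largest integer with $10^{2\ell+2}\le1/\ep$. Set $m_{(a,b)}:=10^{a^2+b^2}\ep^{4(a+b)}$ and
$$
L_0(x^ay^b):=\begin{cases}(-1)^{ab}\,m_{(a,b)}&\mbox{if }a+b\le2\ell+2,\\ 0&\mbox{otherwise.}\end{cases}
$$
By the choice of $\ell$,
\be
|L_0(x^ay^b)|\le\ep^{3(a+b)}. \label{small}
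\ee

Let $q=\sum_\mu q_\mu x^{\mu_1}y^{\mu_2}$ have degree at most $\ell$. For $e\in\NN_0^2$ with $e_1+e_2\le2$ let $N_e:=\sum_\mu q_\mu^2m_{2\mu+e}$. We have
$$
m_{\mu+\nu+e}=10^{-|\mu-\nu|^2}\sqrt{m_{2\mu+e}\,m_{2\nu+e}},\qquad\quad
\sum_{\beta\in\ZZ^2\setminus\{0\}}10^{-|\beta|^2}\le\left(\tfrac{11}9\right)^2-1<\tfrac12,
$$
with Euclidean norms in the exponents. So the off-diagonal terms of $L_0(x^{e_1}y^{e_2}q^2)$ add up to at most $N_e/2$ in modulus, while the diagonal ones add up to $(-1)^{e_1e_2}N_e$. Hence
$$
\tfrac12N_e\le(-1)^{e_1e_2}L_0(x^{e_1}y^{e_2}q^2)\le\tfrac32N_e .
$$
In particular $L_0(q^2)$, $L_0(xq^2)$ and $L_0(yq^2)$ are nonnegative. Comparing term by term, we find $N_{(1,1)}\ge100\,\ep^8N_{(0,0)}$ and $N_{(2,0)},N_{(0,2)}\le10^{8\ell+4}\ep^8N_{(0,0)}\le\ep^4N_{(0,0)}$. Since $\tilde g_1=1-\ep^2-x^2-y^2$ and $\tilde g_4=\ep(-xy-\ep^8)$, it follows that
$$
L_0(\tilde g_1q^2)\ge\left(\tfrac{1-\ep^2}2-3\ep^4\right)N_{(0,0)}\ge0,\qquad
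L_0(\tilde g_4q^2)\ge\ep^9\left(50-\tfrac32\right)N_{(0,0)}\ge0 .
$$

Now let $g\in\{1,g_1,\dots,g_4\}$ and $\deg p\le\Lambda$, and let $q$ be the part of $\tilde p$ of degree at most $\ell$. The polynomial $\tilde g\,(\tilde p^2-q^2)$ contains only monomials of degree $j>\ell$. There are $j+1$ monomials of degree $j$. By (\ref{coeff}) and $\|\tilde g\|_1\le3$, each has a coefficient of modulus at most $3(j+1)^2\ep^{-j}\Gamma\int_\Omega p^2$. Using (\ref{small}), $L_0(\tilde gq^2)\ge0$, and $g\ge\ep^3$ on $\Omega$, we get
$$
L(gp^2)\ge\Big[\ep^4-3\Gamma\sum_{j>\ell}(j+1)^3\ep^{2j}\Big]\int_\Omega p^2\ \ge\ \left[\ep^4-C\,\Gamma\ep^\ell\right]\int_\Omega p^2 .
$$
Choose $\sqrt\ep=(10C_1\Lambda)^{-1}\log^2\Lambda$. For large $\Lambda$ we have $\Lambda^{-2}\le\ep\le\Lambda^{-1}$ and $\ell\ge\frac15\log\Lambda$. Thus $\Gamma\ep^\ell\le C_1\Lambda^6\exp(-\frac1{10}\log^2\Lambda)$, whereas $\ep^4\ge\Lambda^{-8}$. So $L\ge0$ on $\Q_\Lambda$ for large $\Lambda$, and the second bound follows. \hfill$\square$

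\subsection{Proof of proposition \ref{decomp}: decomposition into squares}
\label{proofFP}

We show by induction on $n$ that a smooth $F\ge0$ on $\RR^n$, bounded together with all its derivatives, is the sum of the squares of an admissible family. We follow \cite{FefPho}. Here ``bounded'' means bounded as required of the $C_\gamma$ in the statement, while $a,c_0,c_1,c_2$ are small positive constants depending only on $n$. For $n=0$ we take $\sqrt F$, with scale $1$.

Let $n\ge1$. Dividing $F$ by a bounded constant, we may assume that its derivatives of order $0,\dots,4$ have norm at most $1$ as multilinear forms. Let
$$
\rho(x):=\max\left\{F(x)^{1/4},\|F''(x)\|^{1/2}\right\}\le1,\qquad\quad U:=\{x:\rho(x)>0\}.
$$
Outside $U$ we have $F=0$. For $x\in U$ let $F_x(y):=\rho(x)^{-4}F(x+\rho(x)y)$. Then
$$
\max\{F_x(0),\|F_x''(0)\|\}=1,\qquad\qquad\|F_x^{(4)}\|\le1,
$$
and the higher derivatives of $F_x$ are bounded because $\rho\le1$. For a unit vector $e$, Taylor's formula and $F_x(\pm te)\ge0$ give
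$$
\left|t\,F_x'(0)e+\tfrac{t^3}6F_x'''(0)(e,e,e)\right|\le1+\tfrac{t^2}2+\tfrac{t^4}{24}.
$$
Taking $t=1,2$ we bound $F_x'(0)$ and $F_x'''(0)$. So all derivatives of $F_x$ are bounded on $|y|\le1$, those of order at most $4$ by constants depending only on $n$. In particular $\rho$ varies slowly:
\be
\tfrac12\rho(x)\le\rho(x')\le2\rho(x)\qquad\mbox{if }|x'-x|\le c_0\rho(x). \label{slow}
\ee
We distinguish two cases, according to a threshold $a\le\frac14$ fixed below.

If $F_x(0)\ge a$, then $F_x\ge a/2$ on a ball around $0$ whose radius depends only on $n$ and $a$. There $\sqrt{F_x}$ has bounded derivatives.

If $F_x(0)<a$, then $F_x''(0)$ has an eigenvalue $\pm1$. A unit eigenvector $e$ with eigenvalue $-1$ would give $F_x(e)+F_x(-e)\le2a-1+\frac1{12}<0$. So after a rotation $\partial_n^2F_x(0)=1$: the direction $y_n$ is stiff. Write $y=(y',y_n)$, and choose $c_1\le\frac12$ such that $\partial_n^2F_x\ge\frac12$ for $|y'|,|y_n|\le c_1$. Positivity of $F_x$ at distance $\sqrt a$ from $0$ gives $|F_x'(0)|\le C\sqrt a$. Hence we can fix $a$ and $c_2\le c_1$ such that $|\partial_nF_x(y',0)|<c_1/4$ for $|y'|\le c_2$. For these $y'$ the equation $\partial_nF_x(y',Y)=0$ has exactly one solution $Y(y')\in(-c_1,c_1)$, the bottom of the well. By the implicit function theorem $Y$ is smooth with bounded derivatives. Taylor's formula around it reads
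\be
F_x(y)=G(y')+\big(y_n-Y(y')\big)^2H(y), \label{split}
\ee
where
$$
G(y'):=F_x(y',Y(y'))\ge0,\qquad H(y):=\int_0^1(1-t)\,\partial_n^2F_x\big(y',Y+t(y_n-Y)\big)\,dt\ge\tfrac14 .
$$
The last term of (\ref{split}) is the square of a function with bounded derivatives. Multiply $G$ by a fixed nonnegative bump function, supported in $|y'|<c_2$ and equal to $1$ for $|y'|\le c_2/2$. The inductive hypothesis then gives $G=\sum_\mu\varphi_\mu^2$ for $|y'|\le c_2/2$, with an admissible family of scales $\delta_\mu$.

Let $c\le c_0$, depending only on $n$, be so small that in both cases the above holds for $|y|\le c$. By (\ref{slow}) and the Whitney-type covering theorem \cite[Lemma 1.4.9, Thm.~1.4.10]{Hor} there are countably many points $x_\nu\in U$ and smooth functions $\chi_\nu$ with the following properties, where $\rho_\nu:=\rho(x_\nu)$. Each $\chi_\nu$ is supported in the ball $|x-x_\nu|<c\rho_\nu$; the overlap of these balls is bounded in terms of $n$; $|\partial^\gamma\chi_\nu|\le C_\gamma\rho_\nu^{-|\gamma|}$; and $\sum_\nu\chi_\nu^2=1$ on $U$. (The last property is obtained by dividing an ordinary partition of unity by the square root of the sum of its squares.) With $y$ the rescaled and rotated variable around $x_\nu$, we take as our family
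$$
\rho_\nu^2\chi_\nu\sqrt{F_{x_\nu}(y)}\quad\mbox{in the first case},\qquad
\rho_\nu^2\chi_\nu\,(y_n-Y)\sqrt H,\quad\rho_\nu^2\chi_\nu\,\varphi_\mu(y')\quad\mbox{in the second},
$$
with scales $\rho_\nu$, $\rho_\nu$ and $\rho_\nu\delta_\mu$ respectively. The squares add up to $F$, the overlap is bounded in terms of $n$, and (\ref{adm}) follows from the Leibniz rule. This completes the induction.

For $F$ on $\TT^n$ we decompose its periodic extension. We then multiply the pieces by the members of a fixed finite family of smooth functions, each supported in a chart of $\TT^n$, whose squares add up to $1$.

\subsection{Proof of proposition \ref{decomp}: reduction of the parity}
\label{parity}

Write $\psi_\nu=\sum_I\psi_{\nu,I}$, where $\psi_{\nu,I}$ is odd in the $\theta_i$ with $i\in I$ and even in the others. Averaging $F=\sum_\nu\psi_\nu^2$ over the $2^n$ sign changes cancels the mixed terms and gives $F=\sum_{\nu,I}\psi_{\nu,I}^2$. The new family is admissible.

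Let $\psi$ be a member, of scale $\delta$, that is odd in two variables $\theta_i,\theta_j$, and set $r:=(\sin^2\theta_i+\sin^2\theta_j)^{1/2}$. Being odd and periodic, $\psi$ vanishes where $\sin\theta_i=0$ and where $\sin\theta_j=0$. Hence both $\psi$ and its gradient vanish where $r=0$. Its second derivatives are bounded by (\ref{adm}), so
\be
|\partial^\gamma\psi|\le Cr^{2-|\gamma|}\qquad\mbox{for }|\gamma|\le2. \label{vanish}
\ee
Choose a smooth dyadic partition $\sum_{l\ge0}\zeta_l(t)^2=1$ of $t>0$, with $\zeta_0=0$ for $t\le\frac12$, $\zeta_0=1$ for $t\ge1$, and $\zeta_l(t)=\zeta(2^lt)$ for $l\ge1$, where $\zeta$ is supported in $[\frac12,2]$. We replace $\psi$ by the functions
$$
\zeta_l(r/\delta)\,\frac{\sin\theta_i}r\,\psi,\qquad\qquad\zeta_l(r/\delta)\,\frac{\sin\theta_j}r\,\psi,\qquad\qquad l\ge0,
$$
with scales $\delta_l:=2^{-l}\delta$. They are smooth, their squares add up to $\psi^2$, and each point lies in at most six of their supports. Each has a definite parity in every variable, and is odd in one variable less than $\psi$.

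The factor multiplying $\psi$ is one of four fixed smooth functions, with bounded derivatives, of $(\sin\theta_i/\delta_l,\sin\theta_j/\delta_l)$. So its derivatives of order $|\gamma|$ are $O(\delta_l^{-|\gamma|})$. On its support $|\partial^\gamma\psi|\le C\delta_l^{2-|\gamma|}$. Indeed this follows from (\ref{adm}) if $l=0$ or $|\gamma|\ge2$, and otherwise from (\ref{vanish}) and $r\le2\delta_l$. Hence, after this replacement is made for all such $\psi$, the family is still admissible. After at most $n-1$ rounds every member is odd in at most one variable. \hfill$\square$

\subsection{Proof of proposition \ref{absorb}}
\label{proofabs}

We write $v\preceq v'$ if $v'-v\in\Q^\square_{C\lambda}$, with $C$ depending only on $n$. This relation is preserved by sums and by multiplication by squares of degree $O(\lambda)$. Let $A_i(\xi_i),B_i(\xi_i)$ be sums of squares in one variable, of degree $O(\lambda)$, with $A_i\le B_i$ on $[-1,1]$. By the Markov--Luk\'acs theorem,
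\be
\prod_iB_i-\prod_iA_i=\sum_i(B_i-A_i)\prod_{j<i}B_j\prod_{j>i}A_j\ \succeq\ 0. \label{tele}
\ee
In particular $T_\alpha^2\preceq1$ for the products $T_\alpha:=\prod_iT_{\alpha_i}(\xi_i)$ of degree $O(\lambda)$. For $v=\sum_\alpha v_\alpha T_\alpha$ let $\|v\|_T:=\sum_\alpha|v_\alpha|$. This is also the sum of the moduli of the Fourier coefficients of $v(\cos\theta)$. By Lagrange's identity $\|v\|_T\sum_\alpha|v_\alpha|T_\alpha^2-v^2$ is a sum of squares. Hence, as in \cite{GKV},
\be
v^2\preceq\|v\|_T^2\qquad\mbox{if }\deg v=O(\lambda). \label{wiener}
\ee

The norm $\|u\|_T$ can be as large as a power of $\lambda$, so we first localize $u$ at the scale of the cutoff. With the notation of (\ref{fejer}) define polynomials $\varphi_a$ by
$$
\varphi_a(\cos\theta):=\Phi_\lambda(\theta-\theta_a)+\Phi_\lambda(\theta+\theta_a),\qquad0\le a<\lambda .
$$
On $[-1,1]$ they are nonnegative and add up to $2$, and at each point one of them is at least $4/\pi^2$. So $\sum_a\varphi_a^2\le4$ and $40\sum_a\varphi_a^4\ge1$ there. For $\mathbf a=(a_1,\dots,a_n)$ let $\varphi_{\mathbf a}:=\prod_i\varphi_{a_i}(\xi_i)$. By (\ref{tele}),
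\be
1\preceq40^n\sum_{\mathbf a}\varphi_{\mathbf a}^4,\qquad\qquad\sum_{\mathbf a}\varphi_{\mathbf a}^2\preceq4^n. \label{partition}
\ee
The mean of $\varphi_a(\cos\theta)^2$ is at most $4/\lambda$, and $u\varphi_{\mathbf a}$ has at most $(5\lambda)^n$ nonzero Fourier coefficients. Parseval's identity and the Cauchy--Schwarz inequality give $\|u\varphi_{\mathbf a}\|_T^2\le20^n$. By (\ref{partition}) and (\ref{wiener}),
$$
u^2\ \preceq\ 40^n\sum_{\mathbf a}(u\varphi_{\mathbf a})^2\varphi_{\mathbf a}^2\ \preceq\ 800^n\sum_{\mathbf a}\varphi_{\mathbf a}^2\ \preceq\ 3200^n .
$$
Since $\pm2u\preceq1+u^2$, the proposition follows. \hfill$\square$

\subsection{Proof of proposition \ref{regularlow}}
\label{proofreglow}

In the first case we use the coordinates $\xi=x$ near the origin, and fix $r>0$ such that all $g_i$ are positive for $|x|\le r$. On the sphere we use the coordinates $\xi=(x_1,\dots,x_d)$ near the north pole, and set $r=1$. In both cases $\min_SW=0$.

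Suppose $W+\ep\in\T_\Lambda$. Then $\vartheta:=\ep\Lambda^4\ge0$, and we must bound $\vartheta$ from below. We may assume $\vartheta\le1$. On $S$ we have $W+\ep=\sum_\nu g_{I_\nu}p_\nu^2$, with $\deg p_\nu\le\Lambda$. Consider the vectors $\bp:=(p_\nu)$ and $\bv:=(\sqrt{g_{I_\nu}}\,p_\nu)$. Near $\xi=0$ the latter is smooth, and
\be
|\bv(\xi)|^2=W(\xi)+\ep . \label{vsquare}
\ee

For a unit vector $y$, restrict $\bp$ to the curve $x=ry\sin\theta$ in the first case, and to the great circle $x=(y\sin\theta,\cos\theta)$ in the second. We obtain a vector-valued trigonometric polynomial of degree at most $\Lambda$, with $|\bp|\le C(\sin^2\theta+\Lambda^{-2})$. Since $\Phi_\Lambda\sin^2\theta\le4\Lambda^{-2}$, we have $|\Phi_\Lambda\bp|\le C\Lambda^{-2}$.

Bernstein's inequality states that $\sup|q'|\le\deg q\,\sup|q|$ for a trigonometric polynomial $q$. It extends to vector-valued $q$ by pairing with unit vectors. Hence $|\partial_\theta^j(\Phi_\Lambda\bp)|\le C\Lambda^{j-2}$ and $|\partial_\theta^j\Phi_\Lambda|\le\Lambda^j$ for $j\le4$. Since $\Phi_\Lambda(0)=1$, the Leibniz rule gives inductively $|\partial_\theta^j\bp|\le C\Lambda^{j-2}$ at $\theta=0$.

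Let $\bv_j$ be the homogeneous part of degree $j$ in the Taylor expansion of $\bv$ at $\xi=0$. Along the line $\xi=sy$ we have $\theta=\arcsin(s/r)$, and the $\sqrt{g_I}$ are finitely many fixed smooth functions near $0$. Therefore
$$
|\bv_j(y)|\le C\Lambda^{j-2}\qquad\mbox{for }j\le4,\ |y|=1 .
$$
The terms of degree $0$ and $2$ in (\ref{vsquare}) give, for $|y|=1$,
$$
|\bv_0|=\vartheta^{1/2}\Lambda^{-2},\qquad\qquad|\bv_1|^2=-2\,\bv_0\cdot\bv_2\le C\vartheta^{1/2}\Lambda^{-2}.
$$
The terms of degree $4$ then give
$$
\left|W-|\bv_2|^2\right|=2\left|\bv_1\cdot\bv_3+\bv_0\cdot\bv_4\right|\le C\vartheta^{1/4}\qquad\mbox{for }|y|=1 .
$$
Now $|\bv_2|^2$ is a sum of squares of quadratic forms. These sums make up a closed cone, which does not contain $W$. Hence $\vartheta\ge c>0$. \hfill$\square$

\begin{thebibliography}{99}
\small
\bibitem{BacRud} F. Bach, A. Rudi, {\it Exponential convergence of sum-of-squares hierarchies for trigonometric polynomials}, SIAM J. Optim. 33 (2023).
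\bibitem{BalMou} L. Baldi, B. Mourrain, {\it On the effective Putinar's Positivstellensatz and moment approximation}, Math. Program. 200 (2023).
\bibitem{BMP} L. Baldi, B. Mourrain, A. Parusi\'nski, {\it On \L ojasiewicz inequalities and the effective Putinar's Positivstellensatz}, J. Algebra 662 (2025).
\bibitem{BalSlo} L. Baldi, L. Slot, {\it Degree bounds for Putinar's Positivstellensatz on the hypercube}, SIAM J. Appl. Algebra Geom. 8 (2024).
\bibitem{BKS} B. Barak, P. Kothari, D. Steurer, {\it Quantum entanglement, sum of squares, and the log rank conjecture}, Proc. STOC 2017.
\bibitem{BerWor} R. Berr, T. W\"ormann, {\it Positive polynomials on compact sets}, Manuscripta Math. 104 (2001).
\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, {\it Real Algebraic Geometry}, Springer, 1998.
\bibitem{BSS} S. Burgdorf, C. Scheiderer, M. Schweighofer, {\it Pure states, nonnegative polynomials and sums of squares}, Comment. Math. Helv. 87 (2012).
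\bibitem{ChoLam} M.-D. Choi, T.-Y. Lam, {\it Extremal positive semidefinite forms}, Math. Ann. 231 (1977).
\bibitem{dKL} E. de Klerk, M. Laurent, {\it Convergence analysis of a Lasserre hierarchy of upper bounds for polynomial minimization on the sphere}, Math. Program. 193 (2022).
\bibitem{FanFaw} K. Fang, H. Fawzi, {\it The sum-of-squares hierarchy on the sphere and applications in quantum information theory}, Math. Program. 190 (2021).
\bibitem{FefPho} C. Fefferman, D. H. Phong, {\it On positivity of pseudo-differential operators}, Proc. Nat. Acad. Sci. USA 75 (1978).
\bibitem{FioPis} G. Fiore, F. Pisacane, {\it Fuzzy circle and new fuzzy sphere through confining potentials and energy cutoffs}, arXiv:1709.04807.
\bibitem{GKV} S. Gribling, E. de Klerk, J. C. Vera, {\it Revisiting the convergence rate of the Lasserre hierarchy for polynomial optimization over the hypercube}, preprint (2025), and its sequel on squared polynomial approximation kernels, preprint (2026).
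\bibitem{HVZ} O. Heijmans-Kuryatnikova, J. C. Vera, L. F. Zuluaga, {\it Degree bounds for Positivstellens\"atze of general semialgebraic sets}, preprint.
\bibitem{Hor} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{Kri} J.-L. Krivine, {\it Anneaux pr\'eordonn\'es}, J. Analyse Math. 12 (1964).
\bibitem{Las} J. B. Lasserre, {\it Global optimization with polynomials and the problem of moments}, SIAM J. Optim. 11 (2001).
\bibitem{LauSlo} M. Laurent, L. Slot, {\it An effective version of Schm\"udgen's Positivstellensatz for the hypercube}, Optim. Lett. 17 (2023).
\bibitem{LauSloS} M. Laurent, L. Slot, {\it An overview of convergence rates for sum of squares hierarchies in polynomial optimization}, preprint (2024).
\bibitem{Nie} J. Nie, {\it Optimality conditions and finite convergence of Lasserre's hierarchy}, Math. Program. 146 (2014).
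\bibitem{NieSch} J. Nie, M. Schweighofer, {\it On the complexity of Putinar's Positivstellensatz}, J. Complexity 23 (2007).
\bibitem{Par} P. A. Parrilo, {\it Semidefinite programming relaxations for semialgebraic problems}, Math. Program. 96 (2003).
\bibitem{PreDel} A. Prestel, C. N. Delzell, {\it Positive Polynomials}, Springer, 2001.
\bibitem{Put} M. Putinar, {\it Positive polynomials on compact semi-algebraic sets}, Indiana Univ. Math. J. 42 (1993).
\bibitem{Sche} C. Scheiderer, {\it Sums of squares of regular functions on real algebraic varieties}, Trans. Amer. Math. Soc. 352 (2000).
\bibitem{Schm} K. Schm\"udgen, {\it The $K$-moment problem for compact semi-algebraic sets}, Math. Ann. 289 (1991).
\bibitem{Schw} M. Schweighofer, {\it On the complexity of Schm\"udgen's Positivstellensatz}, J. Complexity 20 (2004).
\bibitem{Slo} L. Slot, {\it Sum-of-squares hierarchies for polynomial optimization and the Christoffel--Darboux kernel}, SIAM J. Optim. 32 (2022).
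\bibitem{Ste74} G. Stengle, {\it A Nullstellensatz and a Positivstellensatz in semialgebraic geometry}, Math. Ann. 207 (1974).
\bibitem{Ste96} G. Stengle, {\it Complexity estimates for the Schm\"udgen Positivstellensatz}, J. Complexity 12 (1996).
\bibitem{TraToh} H. A. Tran, K.-C. Toh, {\it On the convergence rates of moment-SOS hierarchies approximation of truncated moment sequences}, preprint (2025).
\end{thebibliography}

\end{document}
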